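\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{dfn}{Definition}
\newtheorem{thrm}[dfn]{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\lich}{\mathbb{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\head}[1]{\medskip\noindent\textit{#1. ---}}
\newcommand{\cqfd}{\hfill$\square$\medskip}

\title{\large EXTREMAL K\"AHLER METRICS ACROSS A WALL,\\
AND CUSPS OF POINCAR\'E TYPE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a test configuration breaks a compact K\"ahler manifold $X$ into two
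components, which carry extremal metrics of Poincar\'e type with matching scalar
curvatures. Under a non-degeneracy condition on holomorphic vector fields, we
solve Calabi's problem in all nearby K\"ahler classes of $X$. An extremal metric
exists if and only if one Futaki invariant $W$ is positive. As the class tends to
the initial one, these metrics break into the two cusps along a hyperbolic collar,
whose waist has length asymptotic to an explicit multiple of $\sqrt W$. Where
$W\leq0$, the infimum of the Calabi functional is the energy of a pair of extremal
metrics of Poincar\'e type, which is the limit of a minimising sequence.
\end{abstract}

\section*{Introduction}

Calabi's \emph{extremal metrics} \cite{cal} are the critical points of
$\mathcal C(\omega)=\int_XS(\omega)^2dV$ in a K\"ahler class of a compact manifold
$X$, where $S$ denotes the scalar curvature. The classes which contain one form an
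open subset of the K\"ahler cone \cite{ls}. For polarisations, membership of this
set is now known to be equivalent to a uniform version of relative K-stability
\cite{cc,bj,dz,tru}, while the original form of the Yau--Tian--Donaldson conjecture
fails \cite{liu}. This criterion involves all test configurations at once. It
gives no equation for the boundary of the set, and it does not say what becomes of
the metrics when the class reaches such a \emph{wall}, or crosses it.

An answer is suggested by Donaldson's conjectures on toric varieties
\cite[\S7]{don02}. The manifold should break along a test configuration into pieces
carrying complete extremal metrics of finite volume, and beyond the wall such
pieces should minimise $\mathcal C$. Sz\'ekelyhidi \cite{sze06,sze09} confirmed
this on one of the ruled surfaces of T{\o}nnesen-Friedman \cite{tf}, where the
problem reduces to an ordinary differential equation; see also \cite{acgt}. This
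example led Auvray \cite{auv} to propose extremal metrics with cusps as
degenerations of smooth ones, and to determine their behaviour at infinity. To our
knowledge, the picture has so far been established only for metrics given by
explicit formulae. We prove it here without any ansatz, for a break into two
pieces.

\begin{dfn}[\cite{auv}]
Let $D$ be a smooth divisor in a compact K\"ahler manifold $(Y,\Omega)$, given by
$z=0$ in local coordinates $(z,y)$. A K\"ahler metric $\Omega+dd^c\varphi$ on
$Y\setminus D$ is \emph{of Poincar\'e type and of class $[\Omega]$} if it is
quasi-isometric near $D$ to
$\frac{i\,dz\wedge d\bar z}{|z|^2\log^2|z|}+\sum i\,dy^j\wedge d\bar y^j$, and if
$d\varphi$ is bounded at any order for this model.
\end{dfn}

Throughout, $X$ is connected of dimension $n\geq2$. We call a holomorphic vector
field \emph{Hamiltonian} if it has a zero, and we fix a maximal compact torus $G$
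in the group generated by the Hamiltonian fields of $X$.

\begin{dfn}\label{df_cusp}
A \emph{nodal test configuration} is a compact K\"ahler manifold $\cX$ with a
holomorphic map $\tau:\cX\to\PP^1$, an action of $G\times\C^*$, and an equivariant
bimeromorphic map to $X\times\PP^1$ over $\PP^1$ which is an isomorphism away from
$\tau^{-1}(0)$. We require that $\tau^{-1}(0)=Y_1+Y_2$, where the $Y_i$ are smooth,
connected, and meet transversally along a connected manifold $D$, and that $\C^*$
act trivially on $Y_1$.

Let $A_0\in H^{1,1}(\cX,\R)$ restrict to K\"ahler classes on $Y_1$ and $Y_2$, and to
$\alpha_0$ on $X$. We say that $(\cX,A_0)$ is a \emph{cusp degeneration} of
$(X,\alpha_0)$ if:
\begin{enumerate}
\item[\rm(H1)] $D$ has no non-zero Hamiltonian field, and the $G$-invariant
Hamiltonian fields of $Y_1$ (resp. $Y_2$) tangent to $D$ all come from $G^\C$
(resp. from $\C^*$);
\item[\rm(H2)] each $Y_i\setminus D$ carries a $G\times\mathbb S^1$-invariant
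Poincar\'e type metric $\omega_i$ of class $A_0|_{Y_i}$, and $S(\omega_1)$,
$S(\omega_2)$ are given by the same affine function $\ell_0$ of the moment map of
$G$.
\end{enumerate}
\end{dfn}

The two moment maps in (H2) are normalised by one moment map on $\cX$. If $G$ is
trivial, (H2) says that $\omega_1$ and $\omega_2$ have the same constant scalar
curvature. The basic nodal test configuration is the deformation to the normal cone
of a smooth divisor.

A class $A$ near $A_0$ has a relative Futaki invariant $F(A)$, computed on the
central fibre by formula \eqref{eq_BF} below. The classes $A+2\pi c[Y_1]$, $c\in\R$,
all restrict to the same class $\alpha$ on $X$. We shall see that
$c\mapsto F(A+2\pi c[Y_1])$ has a non-degenerate local minimum near $0$, whose value
we call $W(\alpha)$. The function $W$ is real-analytic near $\alpha_0$ in
$H^{1,1}(X,\R)$, and $W(\alpha_0)=0$. In the three theorems that follow,
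$(X,\alpha_0)$ is assumed to have a cusp degeneration.

\begin{thrm}\label{thm_1}
A class $\alpha$ close enough to $\alpha_0$ contains an extremal metric if and only
if $W(\alpha)>0$.
\end{thrm}

\begin{thrm}\label{thm_2}
Let $\alpha\to\alpha_0$ with $W(\alpha)>0$. The extremal metrics in $\alpha$ have
uniformly bounded curvature. Once carried to suitable fibres of $\cX$, they converge
smoothly to $\omega_i$ on the compact subsets of $Y_i\setminus D$. In between, they
are locally asymptotic to the product of a constant scalar curvature metric on $D$
with a hyperbolic collar. The length $l$ of the central circles of the collar
satisfies
\[
 l^2\sim\frac{4\pi\,W(\alpha)}{\Vol(D)} .
\]
\end{thrm}

\begin{thrm}\label{thm_3}
Let $\alpha$ be close enough to $\alpha_0$, with $W(\alpha)\leq0$. There exist a
class $A'$ on $\cX$ restricting to $\alpha$, and extremal Poincar\'e type metrics
$\omega_i'$ on $Y_i\setminus D$ of classes $A'|_{Y_i}$, such that
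\[
 \inf_{\omega\in\alpha}\mathcal C(\omega)=\mathcal C(\omega_1')+\mathcal C(\omega_2').
\]
Some minimising sequence has bounded curvature and converges to
$(\omega_1',\omega_2')$ as in Theorem \ref{thm_2}.
\end{thrm}

Thus a single test configuration decides existence in a whole neighbourhood of
$\alpha_0$, transcendental classes included. The proof of Theorem \ref{thm_3} also
shows that the same test configuration, twisted by $G^\C$, gives a sharp lower
bound for $\mathcal C$ of the kind introduced in \cite{don05}; see \cite{his} for
recent work on such bounds.

When the central fibre is \emph{smooth} and has constant scalar curvature, existence
nearby reduces to a finite-dimensional problem by deformation theory
\cite{sze10,st}. The geometry does not degenerate in that situation, whereas here
the diameter diverges and a circle collapses. Hyperbolic collars are classical in
the plumbing of Riemann surfaces \cite{wol}, and cusps occur as limits of negative
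K\"ahler--Einstein metrics \cite{tia,fhj}; there, existence is known in advance and
no wall appears. Earlier perturbation results for Poincar\'e type metrics blow up
points \cite{sek}, create cusps at points \cite{fen}, or replace a cusp by a cone of
small angle \cite{aoi}.

Let us be clear about the scope of the results. The existence of $\omega_1$ and
$\omega_2$, for the one class $A_0$, is a hypothesis. We do not treat central fibres
with triple points. Nor do we allow Hamiltonian fields on $D$, in whose presence
Poincar\'e type behaviour meets further obstructions \cite{aas,sek}.

Our starting point is the main theorem of \cite{auv}, and the proof has two further
ingredients. The first is a linear estimate, uniform in the length of the collar, in
an unweighted norm which controls $d\varphi$ but not $\varphi$. It absorbs the errors
caused by a change of class, which do not decay along the cusps. The second concerns
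the obstruction to solving the equation. This obstruction has size $l^2$, far below
the accuracy of our approximate solutions. We compute it by cutting the solution in
the collar, closing it up with a cusp, and using the invariance of Futaki integrals.

\head{Organisation of the article} Part \ref{s_model} proves a Liouville theorem on
the product models. In Part \ref{s_graft} we graft the two cusps together and define
$W$. Part \ref{s_stable} constructs the extremal metrics when $W>0$, and proves
Theorem \ref{thm_2}. Part \ref{s_unstable} deals with $W\leq0$: it completes Theorem
\ref{thm_1} and proves Theorem \ref{thm_3}. Examples, with and without symmetries,
are given in Part \ref{s_ex}.

\section{The model case: cusps and collars}\label{s_model}

\head{Conventions} We write $dd^c=i\partial\bar\partial$,
$\Delta=\operatorname{tr}_\omega dd^c$,
$S=\operatorname{tr}_\omega\operatorname{Ric}$ and $dV=\omega^n/n!$. We set
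$\cD=\bar\partial\nabla^{1,0}$, and $\lich=\Re\,\cD^*\cD$ on real functions. When
$\omega$ varies in the direction $dd^cf$,
\begin{equation}\label{eq_var}
 \delta S=-\overline{\cD^*\cD f}+g^{j\bar k}f_jS_{\bar k},\qquad
 \delta(dV)=\Delta f\,dV .
\end{equation}
A \emph{potential} of a holomorphic $(1,0)$-field $V$ for a closed $(1,1)$-form
$\omega$ is a function $h$ with $\iota_V\omega=i\bar\partial h$. Then
$\mathcal L_{\Re V}\omega=dd^c\Re h$. For $\omega+dd^c\varphi$ we always use the
potential $h+V\varphi$. On a compact K\"ahler manifold, $V$ has a potential if and
only if it is Hamiltonian, if and only if it is annihilated by all holomorphic
$1$-forms \cite{ls}. On a complete manifold, the divergence of a vector field has
integral zero when the field and its divergence are integrable \cite{gaf}. This
justifies all our integrations by parts.

\head{A Liouville theorem} Let $(D,\omega_D)$ be compact and connected, of constant
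scalar curvature $S_D$, with no non-zero Hamiltonian field. Let $a>0$,
$\zeta\in\C$ and $s=\zeta+\bar\zeta$. Consider the product metric
\begin{equation}\label{eq_model}
 \frac{a\,i\,d\zeta\wedge d\bar\zeta}{\nu(s)^2}+\omega_D ,
\end{equation}
either with $\nu(s)=s$ on $\{s>0\}$, the \emph{cusp model}, or with $\nu(s)=\sin s$
on $\{0<s<\pi\}$, the \emph{collar model}. The first factor is complete, of scalar
curvature $-2/a$. On functions of $s$ and $y\in D$ we have
\[
 \lich=\Delta_s^2+2\Delta_s\Delta_D-\tfrac2a\Delta_s+\lich_D,
 \qquad \Delta_s=a^{-1}\nu^2\partial_s^2 .
\]

\begin{prop}\label{prop_liouville}
Let $f(s,y)$ satisfy $\lich f=0$, with $df$ bounded. Then $f$ is constant on the cusp
model, and is an affine function of $s$ on the collar model.
\end{prop}

\head{Proof} As $\lich$ kills constants, Schauder estimates bound $df$ at any order.
Set $u=\Delta_sf$, and consider the bounded function
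\[
 U(s)=\int_D\big(u^2+|\cD_Df|^2\big)\,dV_D .
\]
We drop the squares of the first derivatives in $s$, and use the equation:
\[
 \Delta_sU\geq2\int_Du\,(\Delta_su+\lich_Df)\,dV_D
 =2\int_Du\big(\tfrac2au-2\Delta_Du\big)dV_D\geq\frac4a\int_Du^2\,dV_D .
\]
So $U$ is convex. If it attains its supremum, it is constant. Then $u=0$, the equation
becomes $\lich_Df=0$, and $U=0$.

Otherwise, let $U(s_j)\to\sup U$, where $s_j$ tends to an end of the interval. Use the
variable $s/s_j$, or $(\pi-s)/(\pi-s_j)$ at the end $\pi$ of the collar, and subtract
constants from $f$. A subsequence converges to a solution on the cusp model, whose
function $U$ has the same supremum and attains it. So $\sup U=0$ in every case.

Now $\cD_Df=0$ shows that $f$ depends only on $s$, and $u=0$ that it is affine. On the
cusp model $|ds|$ is unbounded, so $f$ is constant there. \cqfd

\section{Grafting the two cusps}\label{s_graft}

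\subsection{The geometry of the fibres}

\head{Vector fields and classes} Let $T=G\times\mathbb S^1$. All forms and Hermitian
metrics on $\cX$ are chosen $T$-invariant. Let $\Xi$ be the generator of the
$\C^*$-action, with $\Xi\tau=\tau$. We denote by $H$ its potential which vanishes on
$Y_1$.

The fields of $G$ are Hamiltonian on $\cX$, hence on $Y_i$ and $D$. By (H1) they vanish
on $D$, and are multiples of $\Xi$ on $Y_2$. If one of them vanishes on $Y_2$, it also
acts trivially on the normal bundle of $Y_2$, since it preserves $\tau$; so it is zero.
Thus either $G$ is a circle, whose complexification is generated by a field $Z$ equal to
$\Xi$ on $Y_2$, with real potential $m$; or $G$ is trivial, and we set $Z=0$, $m=0$.

Let $\sigma_i$ be the canonical section of $\mathcal O(Y_i)$. Choose Hermitian metrics
such that, near the central fibre,
\[
 \rho:=-\log|\sigma_1|^2\geq1,\qquad \rho':=-\log|\sigma_2|^2\geq1,\qquad
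 R:=\rho+\rho'=-\log|\tau|^2+\text{const}.
\]
The form $\theta=dd^c\rho$ extends smoothly and represents $2\pi[Y_1]$. The functions
$\Xi\rho$ and $Z\rho$ are smooth, and $\Xi\rho=-1$ on $Y_1$. For $\theta$ we use the
potentials $H=\Xi\rho+1$ and $m=Z\rho$.

Pulling back from $X\times\PP^1$, choose smooth closed $(1,1)$-forms $\theta_\beta$ on
$\cX$ which restrict to $\beta\in H^{1,1}(X,\R)$. We take them and their potentials
linear in $\beta$. We shall use the classes
\[
 A=A_0+[\theta_\beta]+c[\theta],\qquad\text{which restrict to }\alpha=\alpha_0+\beta .
\]
For a $G$-invariant metric in $\alpha$, let $\ell_\alpha(m)$ be the $L^2$ projection of
$S$ onto the affine functions of $m$. The affine function $\ell_\alpha$ does not depend
on the metric \cite{fm}, and is real-analytic in $\alpha$. With our normalisations it
depends neither on $c$ nor on the fibre, because the values of $m$ at the fixed points
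of $G$ do not. We set
\[
 E(\omega)=S(\omega)-\ell_\alpha(m),
\]
on the central fibre as well. A metric on $X$ with $E=0$ is extremal.

\head{Charts} For small $\eps>0$, let $X_\eps\cong X$ be the fibre on which $\tau>0$ and
$R=\pi/\eps$. Let $X_0$ be the disjoint union of the $Y_i\setminus D$. Define
\[
 r=\frac{\eps}{\sin\eps\rho}\ \text{ on }X_\eps,\qquad
 r=\frac1{\rho'}\ \text{ on }Y_1\setminus D,\qquad
 r=\frac1\rho\ \text{ on }Y_2\setminus D .
\]
Then $1\leq r\min(\rho,\rho')\leq\pi/2$. On $X_\eps$, the function
$x=\eps\cot\eps\rho$ satisfies $r^2=x^2+\eps^2$, and
\begin{equation}\label{eq_ddc}
 dd^c\log r=r^2\,i\partial\rho\wedge\bar\partial\rho-x\,\theta .
\end{equation}

Cover $D$ by finitely many coordinate systems $(z,z',y)$ with $Y_1=\{z=0\}$,
$Y_2=\{z'=0\}$ and $\tau=zz'$. Around a point $q\in X_\eps$ where $r$ is small, we use
the coordinates
\[
 (\zeta,y),\qquad \zeta=-r(q)\log\big(z/z(q)\big),\qquad|\zeta|<\tfrac1{10},
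\]
with $z'$ in place of $z$ on $Y_1$. They unwrap the circles $|z|=\text{const}$.
Elsewhere we use finitely many charts of $\cX$ in which $\tau$ is a coordinate. H\"older
norms, with a fixed exponent $\gamma\in(0,1)$, and estimates ``at any order'' refer to
these charts.

In a chart of the first kind, $r$ is comparable to $r(q)$, and $z,z'$ are
$O(e^{-1/(4r(q))})$ at any order. Hence smooth forms on $\cX$ are bounded at any order,
while $Z$, and $\Xi$ on $Y_2$, are $O(r)$ at any order. If $\Omega$ is a smooth form
with $\Omega|_D=\omega_D$, then \eqref{eq_ddc} gives
\begin{equation}\label{eq_neck}
 \Omega+a\,dd^c\log r=ar^2\,\frac{i\,dz\wedge d\bar z}{|z|^2}+\omega_D+O(r)
\end{equation}
at any order. Within the same error, $r$ can be computed on the right from
$\rho(q)-\log|z/z(q)|^2$ instead of $\rho$. The first term is then hyperbolic, of
scalar curvature $-2/a$.

\head{Limits} Let $\eps_j\to0$, the value $0$ being allowed, and let
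$q_j\in X_{\eps_j}$. After extraction, one of the following occurs.
\begin{enumerate}
\item[(a)] $q_j$ converges to a point of $X_0$.
\item[(b)] $r(q_j)\to0$ and $\eps_j/r(q_j)\to0$. We put $s=r(q_j)\rho$ or
$s=r(q_j)\rho'$, whichever is smaller at $q_j$. Then \eqref{eq_neck} converges to the
cusp model.
\item[(c)] $r(q_j)/\eps_j$ is bounded. We put $s=\eps_j\rho$. Then \eqref{eq_neck}
converges to the collar model.
\end{enumerate}
In cases (b) and (c), suppose that $df_j$ is bounded in $C^{3,\gamma}$. Then a
subsequence of $f_j-f_j(q_j)$ converges in $C^4_{\rm loc}$ to a globally defined
function of $(s,y)$. Indeed the period of $\operatorname{Im}\zeta$ is $2\pi r(q_j)$, and
a change of the coordinates $(z,z',y)$ moves $\zeta$ by $O(r(q_j))$.

\subsection{Approximate solutions}

We use the following theorem of Auvray \cite{auv}. \emph{Along a smooth divisor, an
extremal metric of Poincar\'e type equals}
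\[
 \frac{a\,i\,dz\wedge d\bar z}{|z|^2\log^2(|z|^2)}+\omega_D
 +O\big(\big|\log|z|\big|^{-\delta}\big)
\]
\emph{at any order, for some $a,\delta>0$ and some extremal metric $\omega_D$ in the
restricted class.} We also use the uniqueness of extremal metrics up to the group
generated by the Hamiltonian fields \cite{bb,cal2}.

\begin{lem}\label{lem_graft}
Assume {\rm(H1)}. Let $\omega_1,\omega_2$ be $T$-invariant extremal Poincar\'e type
metrics, whose classes are the restrictions of a class $[\Omega]$ of $\cX$, and whose
scalar curvatures have the same limit along $D$. There exist $a>0$, $\omega_D$, smooth
forms $\Omega^k\in[\Omega]$ and positive numbers $\eps(k)\to0$ such that
\[
 \omega^k_\eps=\Omega^k+a\,dd^c\log r,\qquad 0\leq\eps\leq\eps(k),
\]
are K\"ahler metrics on $X_\eps$ with the following properties.
\begin{enumerate}
\item[\rm(i)] These metrics, their inverses, and the differentials of their potentials
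relative to $\Omega$ are bounded at any order, uniformly in $k$ and $\eps$.
\item[\rm(ii)] For fixed $k$, $\omega^k_\eps\to\omega^k_0$ smoothly on compact subsets of
$X_0$. Moreover $\omega^k_0=\omega_i+dd^cu^k$, with $du^k\to0$ uniformly at any order.
\item[\rm(iii)] If $k_j\to\infty$ and $\eps_j\leq\eps(k_j)$, then around $q_j$ the metrics
converge to $\omega_i$ in case {\rm(a)}, and to the models \eqref{eq_model} in cases
{\rm(b)} and {\rm(c)}.
\end{enumerate}
\end{lem}

\head{Proof} By (H1), the two metrics induced on $D$ have constant scalar curvature and
coincide. Call this metric $\omega_D$. The limit of $S(\omega_i)$ is $S_D-2/a_i$, so
$a_1=a_2=:a$. Adding to $\Omega$ the $dd^c$ of a smooth function, we may assume
$\Omega|_D=\omega_D$. Write
\[
 \omega_i=\Omega+dd^c(a\log r+\psi_i),
\]
with $\psi_i$ invariant. Then $d\psi_i$ is bounded at any order, and $dd^c\psi_i\to0$
along $D$ by Auvray's theorem. Every limit of $\psi_i-\psi_i(q_j)$ on the cusp model is
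therefore pluriharmonic, hence constant by Proposition \ref{prop_liouville}. So
$d\psi_i\to0$ along $D$, at any order.

Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. Choose $q_{i,k}\in Y_i$ where $r=e^{-k}$, and set
\[
 \psi_i^k=\chi(-\log r-k)\,\big(\psi_i-\psi_i(q_{i,k})\big).
\]
The sets $\{e^{-k-1}\leq r\leq e^{-k}\}\subset Y_i$ are connected, of bounded diameter.
Hence $d(\psi_i^k-\psi_i)\to0$ uniformly at any order. Extend $\psi^k_i$ to an invariant
smooth function on $\cX$ whose support misses the other component, and let
$\Omega^k=\Omega+dd^c(\psi_1^k+\psi_2^k)$. We keep only large values of $k$.

Property (ii) is now clear. For fixed $k$ we have $\Omega^k=\Omega$ near $D$, so
\eqref{eq_neck} holds on a set $\{r\leq\delta_k\}$, and we may take $\delta_k\to0$. Choose
$\eps(k)\leq\delta_k/k$ so small that, on $\{r\geq\delta_k/2\}$, the local expressions of
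$\omega^k_\eps$ and of its potential are within $1/k$ in $C^k$ of those of $\omega^k_0$.
This gives (i) and (iii). \cqfd

For these metrics, $\Vol\{r\leq\delta\}=O(\delta)$. So if uniformly bounded functions on
$X_\eps$ converge locally uniformly to a function on $X_0$, their integrals converge. We
refer to this as \emph{dominated convergence}. Note also that $m-m(D)=O(r)$ at any order,
where $m(D)$ is the value on $D$ of the potential of $Z$ for $\Omega$.

We apply Lemma \ref{lem_graft} to the metrics of (H2); thus
\begin{equation}\label{eq_a}
 S_D-2/a=\ell_0(m(D)).
\end{equation}
For $P=(k,\eps,\beta,c)$ with $\eps\leq\eps(k)$ and $(\beta,c)$ small, set
\[
 \Omega_P=\Omega^k+\theta_\beta+c\,\theta,\qquad
 \omega_P=\Omega_P+a\,dd^c\log r\quad\text{on }X_\eps .
\]
A sequence of parameters is \emph{admissible} if $k\to\infty$, $0<\eps\leq\eps(k)$ and
$(\beta,c)\to0$. Until the end of Part \ref{s_stable}, $o(1)$ denotes a quantity which
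tends to $0$ along every admissible sequence. We are free to decrease the numbers
$\eps(k)$.

In the three limits (a), (b), (c), the function $S(\omega_P)-\ell_0(m)$ becomes zero, by
(H2) and \eqref{eq_a}. So it is $o(1)$ at any order. Projecting onto the affine functions
of $m$ gives $\ell_{\alpha_0}=\ell_0$. Therefore
\begin{equation}\label{eq_error}
 E(\omega_P)=o(1)\quad\text{at any order.}
\end{equation}

\subsection{The function $W$}

For a $G$-invariant Poincar\'e type metric of class $A|_{Y_2}$, set
\begin{equation}\label{eq_BF}
 B(A)=\int_{Y_2\setminus D}E\,dV,\qquad F(A)=\int_{Y_2\setminus D}H\,E\,dV .
\end{equation}
The second integral is a relative version of the Futaki character of \cite{auv2}. We
shall see in \eqref{eq_slope} that it is the slope of the relative K-energy along the
test configuration.

\begin{lem}\label{lem_fut}
On each $Y_i\setminus D$, the integrals of $E$, $HE$ and $mE$ do not depend on the
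$G$-invariant Poincar\'e type metric of class $A|_{Y_i}$. The functions $B$ and $F$ are
real, and real-analytic in $(\beta,c)$ near $0$. They satisfy
\[
 B(A_0)=F(A_0)=0,\qquad \partial_cF=B,\qquad
 \partial_cB(A_0)=b:=\frac{4\pi\Vol(D)}a .
\]
\end{lem}

\head{Proof} Let $h$ be $1$, $H$ or $m$. Vary the metric by $dd^cf$, and $h$ by
$g^{j\bar k}f_jh_{\bar k}$. Then \eqref{eq_var} gives
\begin{equation}\label{eq_fut}
 \delta(hE\,dV)=\Big(-h\,\overline{\cD^*\cD f}+g^{j\bar k}(hEf_j)_{\bar k}\Big)dV .
\end{equation}
Since $\cD h=0$, this has integral zero when $df$ is bounded at any order. This proves
the first assertion. Computing with the $T$-invariant metrics
$\omega_2+\theta_\beta+c\theta$ shows that $B$ and $F$ are real and analytic. They vanish
at $A_0$ because $E(\omega_2)=0$.

Differentiating in $c$ amounts to taking $f=\rho$, except that $\delta H=\Xi\rho+1$. On
$Y_2$ we have $\rho=O(1/r)$ and $H=O(r)$ at any order. So \eqref{eq_fut} still has
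integral zero for $h=H$. The extra constant in $\delta H$ gives $\partial_cF=B$.

The Ricci form of a Poincar\'e type metric differs from a smooth representative of
$2\pi(c_1(Y_2)-[D])$ by the $dd^c$ of a function with bounded derivatives. Hence
\[
 \int_{Y_2\setminus D}S\,dV=2\pi\,(c_1(Y_2)-[D])\cdot\frac{A^{n-1}}{(n-1)!} .
\]
As $[\theta]|_{Y_2}=2\pi[D]$, adjunction shows that the derivative in $c$ at $A_0$ is
$2\pi S_D\Vol(D)$. Next, $\ell_0(m)-\ell_0(m(D))$ is a constant multiple of $H$ on $Y_2$,
and $\int(\Xi\rho+H\Delta\rho)\,dV=0$. So
\[
 \partial_c\int_{Y_2\setminus D}\ell_0(m)\,dV=\ell_0(m(D))\int_{Y_2\setminus D}\Delta\rho\,dV
 =2\pi\,\ell_0(m(D))\Vol(D).
\]
We conclude with \eqref{eq_a}. \cqfd

For $\alpha$ near $\alpha_0$, the equation $B=0$ thus has a unique small solution
$c=c(\alpha)$, which is a non-degenerate local minimum of $F$. We define $W(\alpha)$ to be
the value of $F$ there. Then
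\begin{equation}\label{eq_taylor}
 B=(b+o(1))\,(c-c(\alpha)),\qquad
 F=W(\alpha)+\tfrac12(b+o(1))\,(c-c(\alpha))^2 .
\end{equation}

\section{The stable side of the wall}\label{s_stable}

\subsection{Solving up to a finite-dimensional error}

All functions in this section are real and $G$-invariant. Equip $X_0$ with
$(\omega_1,\omega_2)$. Let $K$ be the space of functions on $X_0$ which are affine in $m$
on $Y_1$ and affine in $H$ on $Y_2$. Its dimension is $N=3+\dim G$.

\begin{lem}\label{lem_ker}
Let $f$ be a function on $X_0$ with $df\in C^{3,\gamma}$. Then $\lich f$ is
$L^2$-orthogonal to $K$, and $\lich f=0$ only if $f\in K$.
\end{lem}

\head{Proof} We have $f=O(1+|\log r|)$, so we may integrate by parts. This gives the first
claim, and shows that $\lich f=0$ forces $V=\nabla^{1,0}f$ to be holomorphic. As $V$ is
bounded for $\omega_i$, it extends to a field on $Y_i$ tangent to $D$. If $\xi$ is a
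holomorphic $1$-form on $Y_i$, the constant $\xi(V)=g^{j\bar k}(f\xi_j)_{\bar k}$ has
integral zero, so it vanishes. Thus $V$ is Hamiltonian, and (H1) makes it a complex
multiple of $Z$ on $Y_1$ and of $\Xi$ on $Y_2$. The difference between $f$ and the same
multiple of $m$, resp. $H$, is holomorphic and square integrable for a smooth metric on
$Y_i$. So it is constant. Taking real parts gives $f\in K$. \cqfd

Cut off and extend a basis of $K$. We obtain smooth functions $e_1,\dots,e_N$ on $\cX$
whose $L^2(X_0)$ pairing with $K$ is non-degenerate, such that the supports of $e_1,e_2$
miss $Y_1$ and the other supports miss $Y_2$. For $\lambda\in\R^N$ we write
$\lambda\cdot e=\sum\lambda_\mu e_\mu$.

We also fix $N-1$ linear forms on the functions on $X_\eps$. Each has the shape
$f\mapsto f(q^+)-f(q^-)$, where $q^\pm$ depend continuously on $\eps$:
\begin{itemize}
\item one pair of points converges to two points of $Y_2\setminus D$ separated by $H$;
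\item if $G$ is a circle, one pair converges to two points of $Y_1\setminus D$ separated
by $m$;
\item the last pair lies in the collar, at $\eps\rho=\pi/3$ and $\eps\rho=2\pi/3$.
\end{itemize}
We denote by $\Pi f\in\R^{N-1}$ the collection of their values.

\begin{prop}\label{prop_linear}
For $k$ large, $0<\eps\leq\eps(k)$ and $(\beta,c)$ small, let $\lich$ be the operator of
$\omega_P$. Then
\[
 (C^{4,\gamma}(X_\eps)/\R)\times\R^N\longrightarrow C^{\gamma}(X_\eps)\times\R^{N-1},
 \qquad(f,\lambda)\longmapsto(\lich f+\lambda\cdot e,\ \Pi f)
\]
is an isomorphism, and there is a constant $C$ independent of $P$ such that
\[
 \|df\|_{C^{3,\gamma}}+|\lambda|\leq C\big(\|\lich f+\lambda\cdot e\|_{C^\gamma}+|\Pi f|\big).
\]
\end{prop}

\head{Proof} The map has index $0$, so the estimate suffices. Suppose that it fails. Along
some admissible sequence there are $(f_j,\lambda_j)$ for which the left-hand side is $1$,
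while the bracket on the right tends to $0$.

Subtract a constant from $f_j$ near each $Y_i\setminus D$, and extract a limit
$(f,\lambda)$ on $X_0$. It satisfies $\lich f+\lambda\cdot e=0$ and $df\in C^{3,\gamma}$.
By Lemma \ref{lem_ker}, $\lambda=0$ and $f\in K$. The first $N-2$ linear forms then show
that $df=0$.

Schauder estimates in our charts give
\[
 \|df_j\|_{C^{3,\gamma}}\leq C\big(\|\lich f_j\|_{C^\gamma}+\sup|df_j|\big).
\]
As $\lich f_j\to0$, there are points $q_j$ at which $|df_j|$ stays away from $0$. We have
just excluded case (a). In cases (b) and (c) we obtain a non-constant solution of
$\lich f=0$ on a model, with $df$ bounded. By Proposition \ref{prop_liouville}, we are in
case (c) and $f$ is affine in $s$. The last linear form gives $f(\pi/3)=f(2\pi/3)$, a
contradiction. \cqfd

\begin{cor}\label{cor_solve}
For $k$ large, $0<\eps\leq\eps(k)$ and $(\beta,c)$ small, there exist a smooth function
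$\varphi_P$ on $X_\eps$ and $\lambda_P\in\R^N$ such that
\[
 E(\omega_P+dd^c\varphi_P)=\lambda_P\cdot e,\qquad
 \|d\varphi_P\|_{C^{3,\gamma}}+|\lambda_P|=o(1).
\]
For fixed $k$, $d\varphi_P$ and $\lambda_P$ depend continuously on $(\eps,\beta,c)$. If the
first two components of $\lambda_P$ vanish, then $\lambda_P=0$.
\end{cor}

\head{Proof} By \eqref{eq_var},
\[
 E(\omega_P+dd^c\varphi)=E(\omega_P)-\lich\varphi
 +\Re\big(g^{j\bar k}\varphi_jE(\omega_P)_{\bar k}\big)+Q(\varphi),
\]
where $Q$ depends only on $d\varphi$. By Lemma \ref{lem_graft}(i), on the ball
$\|d\varphi\|_{C^{3,\gamma}}\leq\delta$ the Lipschitz constant of $Q$, as a map to
$C^\gamma$, is $O(\delta)$ uniformly in $P$. Impose $\Pi\varphi=0$. Then \eqref{eq_error},
Proposition \ref{prop_linear} and the contraction principle give a solution of size
$o(1)$, unique in a ball of fixed radius. It is smooth by elliptic regularity. The
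linearised problem at this solution is invertible, so the implicit function theorem and
uniqueness give continuity.

Finally, by the definition of $\ell_\alpha$, the function $\lambda_P\cdot e$ is orthogonal
to $1$ and $m$ on $X_\eps$. The pairing of $e_3,\dots,e_N$ with the affine functions of $m$
converges to the non-degenerate pairing on $Y_1$. This proves the last assertion. \cqfd

\subsection{Computing the obstruction}

Set $\kappa=2\pi a\Vol(D)$.

\begin{prop}\label{prop_obstr}
There is an invertible $2\times2$ matrix, continuous in $(\eps,\beta,c)$ for fixed $k$,
which sends the first two components of $\lambda_P$ to a vector $(\Lambda_1,\Lambda_2)$
with
\[
 \Lambda_1=B(A)+o(\eps),\qquad\Lambda_2=F(A)-\kappa\,\eps^2+o(\eps^2).
\]
\end{prop}

\head{Proof} We build a Poincar\'e type metric on $Y_2\setminus D$ out of
$\omega_P+dd^c\varphi_P$, and use it to compute $B(A)$ and $F(A)$.

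\smallskip
\emph{Step 1: transfer to $Y_2$.} Choose an invariant Riemannian metric on $\cX$ for which
$Y_1$ is totally geodesic and orthogonal to $Y_2$. Let $p$ be the nearest point projection
onto $Y_2$. It is $G$-equivariant, and maps $Y_1$ into $D$ near $D$.

In the coordinates $(z,z',y)$, the function $y\circ p-y$ vanishes on $\{z'=0\}$. The
function $z\circ p-z$ vanishes on $\{zz'=0\}$, so it is a combination of $zz'$,
$z\bar z'$, $\bar zz'$ and $\bar z\bar z'$ with smooth coefficients. On $X_\eps$, the
functions $y\circ p-y$ and $\log(z\circ p/z)$ are therefore $O(|z'|)$, as are all their
derivatives in $(\log z,y)$. On $\{\eps\rho\leq\pi/2\}$ we have $|z'|^2=O(e^{-R/2})$, and
passing to the variable $\zeta$ costs only powers of $1/\eps$. Away from $D$, the map $p$
is within $O(|\tau|)$ of a local holomorphic projection.

Hence $p$ maps $X_\eps\cap\{\eps\rho<\pi/2\}$ diffeomorphically onto an open set containing
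$Y_2\cap\{\eps\rho\leq\pi/3\}$. In our charts it is the identity, up to $O(e^{-1/(2\eps)})$
at any order. We use $p$ to view $\varphi_P$ as a function on this set.

\smallskip
\emph{Step 2: closing up with a cusp.} Fix a smooth function $v$ on $(0,\infty)$, with
$v''>0$, such that
\[
 v(s)=-\log\sin s\ \text{ for }s\leq\pi/3,\qquad
 v(s)=-\log s+\text{const}\ \text{ for }s\geq3 .
\]
This is possible because $-\cot(\pi/3)<-1/3$. Fix also a cut-off function $\chi$ equal to
$1$ for $s\leq\pi/6$ and to $0$ for $s\geq\pi/3$. Normalise $\varphi_P$ to vanish at our
chosen point with $\eps\rho=\pi/3$. The region $\{\pi/6\leq\eps\rho\leq\pi/3\}$ is connected
of bounded diameter, so $\varphi_P=o(1)$ in $C^{4,\gamma}$ there. With $s=\eps\rho$, define
on $Y_2\setminus D$
\[
 \hat\omega=\Omega_P+dd^c\big(a\,v(s)+\chi(s)\,\varphi_P\big).
\]

On $\{s\leq\pi/6\}$, the local expressions of $\hat\omega$ and of $\omega_P+dd^c\varphi_P$
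differ in $C^2$ by $O(e^{-\delta/\eps})$, for some $\delta>0$ and with a constant depending
on $k$. The same holds for their moment maps. After decreasing $\eps(k)$, we get
\begin{equation}\label{eq_inner}
 E(\hat\omega)=\lambda_P\cdot e+O(\eps^3)\qquad\text{on }\{s\leq\pi/6\}.
\end{equation}
On $\{s\geq\pi/6\}$, where $v''$ is comparable to $s^{-2}$, we have as in \eqref{eq_neck}
\begin{equation}\label{eq_outer}
 \hat\omega=a\eps^2v''(s)\,\frac{i\,dz\wedge d\bar z}{|z|^2}+\omega_D+o(1),
\end{equation}
uniformly in $C^2$. So $\hat\omega$ is positive. It is a $G$-invariant Poincar\'e type metric
of class $A|_{Y_2}$, and it depends continuously on $(\eps,\beta,c)$.

Let $\hat H$ be the real part of the potential $H$ for $\hat\omega$, and set
\[
 \Lambda_1=\int_{Y_2\setminus D}(\lambda_P\cdot e)\,d\hat V,\qquad
 \Lambda_2=\int_{Y_2\setminus D}\hat H\,(\lambda_P\cdot e)\,d\hat V .
\]
These are linear in the first two components of $\lambda_P$. The matrix converges to that of
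the pairing of $(e_1,e_2)$ with $(1,H)$, so it is invertible.

\smallskip
\emph{Step 3: the contribution of the cusp.} Put $g=2v-\log v''$. This function vanishes
for $s\leq\pi/3$ and is constant for $s\geq3$. The first factor in \eqref{eq_outer} has
scalar curvature $-(\log v'')''/(av'')$. On $\{s\geq\pi/6\}$ we also have $|\Xi|=O(\eps)$,
and the potential of $\Xi$ for $\Omega_P$ is exponentially small, since it vanishes on $D$.
Using \eqref{eq_a}, we obtain uniformly on this region
\[
 E(\hat\omega)=\frac{g''}{a\,v''}+o(1),\qquad\hat H=-a\eps\,v'+o(\eps).
\]
Moreover, $s$ pushes $d\hat V$ forward to $(1+o(1))\,\kappa\eps\,v''\,ds$, a measure of
mass $O(\eps)$. Together with \eqref{eq_inner} and Lemma \ref{lem_fut}, this gives
\begin{align*}
 B(A)&=\Lambda_1+\frac{\kappa\eps}a\int_{\pi/6}^\infty g''\,ds+o(\eps),\\
 F(A)&=\Lambda_2-\kappa\eps^2\int_{\pi/6}^\infty v'g''\,ds+o(\eps^2).
\end{align*}
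The first integral vanishes, because $g'$ has compact support. For the second,
\[
 -\int_{\pi/6}^\infty v'g''\,ds=\int_{\pi/6}^\infty v''g'\,ds
 =\Big[(v')^2-v''\Big]_{\pi/6}^\infty=1,
\]
since $(v')^2-v''$ equals $-1$ for $s\leq\pi/3$ and $0$ for $s\geq3$. \cqfd

\head{Proof of existence in Theorem \ref{thm_1}, and of Theorem \ref{thm_2}}
Let $\alpha\to\alpha_0$ with $W(\alpha)>0$, and set $\eps_*=\sqrt{W(\alpha)/\kappa}$. Choose
$k=k(\alpha)\to\infty$ with $2\eps_*\leq\eps(k)$. Fix $\eta\in(0,1)$ with $b\eta<4\kappa$, and
consider the rectangle
\[
 |c-c(\alpha)|\leq\eta\,\eps_*,\qquad|\eps-\eps_*|\leq\eta\,\eps_* .
\]
By \eqref{eq_taylor} and Proposition \ref{prop_obstr}, we have on its four sides
\begin{align*}
 \Lambda_1&=\eps_*\big(\pm b\eta+o(1)\big)&&\text{for }c=c(\alpha)\pm\eta\eps_*,\\
 \Lambda_2&\geq\eps_*^2\big(\kappa\eta+o(1)\big)&&\text{for }\eps=(1-\eta)\eps_*,\\
 \Lambda_2&\leq\eps_*^2\big(\tfrac12b\eta^2-2\kappa\eta+o(1)\big)&&\text{for }\eps=(1+\eta)\eps_* .
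\end{align*}
For $\alpha$ close to $\alpha_0$, the Poincar\'e--Miranda theorem gives a point of the
rectangle where $\Lambda_1=\Lambda_2=0$. There $\lambda_P=0$ by Corollary \ref{cor_solve}. So
$\omega_P+dd^c\varphi_P$ is an extremal metric of class $\alpha$.

As $\eta$ is arbitrarily small, we can arrange that $\eps/\eps_*\to1$. Elliptic regularity in
our charts improves the estimate on $\varphi_P$ to $d\varphi_P=o(1)$ at any order. The
curvature bound and the convergence statements now follow from Lemma \ref{lem_graft}. For the
Riemannian metric $\omega(\cdot,J\cdot)$, formula \eqref{eq_neck} shows that the circles at
$\eps\rho=\pi/2$ have length $l\sim2\pi\sqrt{2a}\,\eps$. Hence
\[
 l^2\sim\frac{8\pi^2a\,W(\alpha)}{\kappa}=\frac{4\pi\,W(\alpha)}{\Vol(D)} .
\]
By uniqueness, every extremal metric in $\alpha$ is isometric to this one. \cqfd

\section{The wall and the unstable side}\label{s_unstable}

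\subsection{Non-existence}

\head{Moving towards the central fibre} Fix $k,\beta,c$, and regard
$\Omega_P+a\,dd^c\log r$ as a form on the union of the smooth fibres near $\tau^{-1}(0)$. For
this form, $\Xi$ has the real potential $\tilde H=H+a\,\Xi\log r$. Since $\Xi R=-1$, we have
$\Xi\eps=\eps^2/\pi$, and therefore
\[
 \Xi\log r=\frac\eps\pi\,(1-\rho x)-x\,\Xi\rho=O(r).
\]
As $\eps\to0$, this converges to $-\Xi\rho/\rho$ on $Y_2\setminus D$. It converges to $0$ on
$Y_1\setminus D$, where $\eps\rho\to\pi$ and $\Xi\rho=-1$. So $\tilde H$ is uniformly bounded,
and converges locally uniformly to the potential $H$ of the limit metric on $X_0$.

Let $\mu>0$ and $\mu'\in\R$, and let $\Gamma_t$ be the flow of $\Re(-\mu\Xi+\mu'Z)$. It
increases $R$ at speed $\mu$. Pulling back by $\Gamma_t$ to a fixed fibre, we get a path of
$G$-invariant metrics $\omega+dd^c\varphi_t$ of class $\alpha$ on $X$, with
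\begin{equation}\label{eq_path}
 \dot\varphi_t=\Gamma_t^*(-\mu\tilde H+\mu'm).
\end{equation}

\head{End of the proof of Theorem \ref{thm_1}} On $G$-invariant potentials, define the
relative K-energy $\mathcal M_{\rm rel}$ and, for a continuous function $u$ on the moment
interval, the weighted energy $\mathcal E_u$ by
\[
 d\mathcal M_{\rm rel}(\dot\varphi)=-\int_X\dot\varphi\,E\,dV,\qquad
 d\mathcal E_u(\dot\varphi)=\int_X\dot\varphi\,u(m)\,dV,
\]
both vanishing at $0$; see \cite{ajl}. Set
$J(\varphi)=\Vol(X)\sup\varphi-\mathcal E_1(\varphi)$, which is Aubin's functional up to a
bounded term. If $\alpha$ contains an extremal metric, it contains a $G$-invariant one
\cite{cal2}. The coercivity theorem of \cite{ajl} then gives $\delta,C>0$ such that
\begin{equation}\label{eq_coercive}
 \mathcal M_{\rm rel}(\varphi)\geq\delta\inf_{\sigma\in G^\C}J(\sigma\cdot\varphi)-C .
\end{equation}

Take $c=c(\alpha)$, $\mu=1$ and $\mu'=0$ in \eqref{eq_path}. By dominated convergence,
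\begin{equation}\label{eq_slope}
 \lim_{t\to\infty}\frac{\mathcal M_{\rm rel}(\varphi_t)}t
 =\int_{Y_2\setminus D}HE\,dV=F(A)=W(\alpha).
\end{equation}
We show that the infimum in \eqref{eq_coercive} grows at least linearly along $\varphi_t$.
This forces $W(\alpha)>0$.

For a smooth K\"ahler metric on $Y_2$, the divisor $D$ is a local minimum of the moment map
$H$, hence its global minimum. Passing to a Poincar\'e type metric changes neither the
critical values of $H$ nor its limit along $D$. So $H\geq0$ on $Y_2\setminus D$. In the same
way, $m\leq m(D)$ on $Y_1\setminus D$.

Suppose that $G$ is trivial. Then $\mathcal E_1(\varphi_t)/t\to-\int_{X_0}H\,dV<0$. At a point
whose orbit converges to $Y_1\setminus D$, we have $\varphi_t=o(t)$. So $J(\varphi_t)$ grows
at least linearly.

Suppose that $G$ is a circle. On $X_0$ we have $H=(m-m(D))_+$, which is not an affine function
of $m$. Let $u(m)\neq0$ be its component orthogonal to the affine functions of $m$. The measure
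$m_*dV$ is the same on all the $X_\eps$, hence on $X_0$. So $\mathcal E_u$ is invariant under
$G^\C$ and under the addition of constants. If $\sup\varphi=0$, integration along the segment
from $0$ to $\varphi$ gives $|\mathcal E_u(\varphi)|\leq J(\varphi)\sup|u|$. Therefore
\[
 \inf_{\sigma\in G^\C}J(\sigma\cdot\varphi_t)\geq\frac{|\mathcal E_u(\varphi_t)|}{\sup|u|},
 \qquad\text{while}\qquad
 \frac{\mathcal E_u(\varphi_t)}t\longrightarrow-\int_{X_0}u(m)^2\,dV<0 .
\]
This ends the proof. \cqfd

\subsection{The infimum of the Calabi functional}

We first deform the two cusps; compare \cite{ls,sek}.

\begin{lem}\label{lem_deform}
For $A$ near $A_0$, there are $T$-invariant extremal Poincar\'e type metrics $\omega_{i,A}$ of
classes $A|_{Y_i}$, whose scalar curvatures are affine in $m$ on $Y_1$ and in $H$ on $Y_2$. They
depend in a $C^1$ way on $A$, and $\omega_{i,A_0}=\omega_i$.
\end{lem}

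\head{Proof} Let $h\in C^\gamma(X_0)$ be $T$-invariant and orthogonal to $K$. Cut it off on
larger and larger compact sets, using functions of $\log r$. Transfer the results equivariantly
to fibres $X_{\eps_j}$, so close to the central one that the $C^\gamma$ norms stay bounded. Apply
Proposition \ref{prop_linear} along an admissible sequence, and pass to the limit. We get
$\lich f+\lambda\cdot e=h$ on $X_0$, with $df\in C^{3,\gamma}$. By Lemma \ref{lem_ker},
$\lambda=0$, and we may average $f$ over $T$. Thus the image of $\lich$, together with $K$, spans
all invariant $C^\gamma$ functions.

Consider the equation which says that $S(\omega_i+\theta_\beta+c\theta+dd^c\varphi)$ is affine in
$m$, resp. $H$. Its unknowns are the $N$ coefficients and the invariant function $\varphi$, with
$d\varphi\in C^{3,\gamma}$. Its linearisation at $(\omega_1,\omega_2)$ is
$(f,h)\mapsto-\lich f-h$, where $h\in K$. This is surjective, with finite-dimensional kernel, so
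the implicit function theorem applies. Elliptic regularity in our charts bounds $d\varphi$ at any
order. \cqfd

\head{Proof of Theorem \ref{thm_3}} \emph{Step 1: matching the scalar curvatures.} On each
$X_\eps$, the function $E$ is orthogonal to $1$ and $m$. By dominated convergence and Lemma
\ref{lem_fut}, the same is true on $X_0$ for the metrics $\omega_{i,A}$. Let $h_1$ and $h_2$ be the
components of $\mathbf 1_{Y_2}$ and $H$ orthogonal to $1$ and $m$ in $L^2(X_0)$. Then
\[
 E=\mu_1h_1+\mu_2h_2,\qquad
 \begin{pmatrix}B\\F\end{pmatrix}
 =\big(\langle h_i,h_j\rangle\big)\begin{pmatrix}\mu_1\\\mu_2\end{pmatrix},
\]
where the Gram matrix is positive definite and $C^1$ in $A$. By Lemma \ref{lem_fut}, we have
$\mu_1=\mu_2=0$ and $\partial_c\mu_1>0$ at $A_0$. So for each $\alpha$ near $\alpha_0$ there is a
class $A'$, with parameter $c'$, at which $\mu_1=0$.

At $A'$ we have $F=\mu_2\|h_2\|^2$ and $B=O(|F|)$. By \eqref{eq_taylor}, $c'-c(\alpha)=O(|F|)$, and
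then $F=W(\alpha)+O(F^2)$. So $\mu_2$ has the sign of $W(\alpha)$. Set $\mu=-\mu_2\geq0$ and
$\omega_i'=\omega_{i,A'}$, and let $\bar S$ be the mean scalar curvature of $\alpha$. For some
constants $\mu',\mu''$, we have on all of $X_0$
\begin{equation}\label{eq_f}
 f:=S-\bar S=-\mu H+\mu'm+\mu'' .
\end{equation}

\emph{Step 2: upper bound.} By \eqref{eq_f}, $S(\omega_1')$ and $S(\omega_2')$ have the same limit
along $D$. Lemma \ref{lem_graft} applies to this pair. It gives metrics $\omega^k_\eps$ of class
$\alpha$, with bounded curvature, which converge as stated. By dominated convergence,
\[
 \mathcal C(\omega^k_{\eps(k)})\longrightarrow\mathcal C(\omega_1')+\mathcal C(\omega_2')
 =\|f\|_{L^2}^2+\bar S^2\Vol(X).
\]

\emph{Step 3: lower bound.} We must show that $\|S(\omega)-\bar S\|_{L^2}\geq\|f\|_{L^2}$ for every
$\omega\in\alpha$. We may assume $f\neq0$. Let $\mathcal M$ be the K-energy, so that
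$d\mathcal M(\dot\varphi)=-\int\dot\varphi\,(S-\bar S)\,dV$, and let $d$ be the distance on potentials
induced by the $L^2$ norm. Chen's inequality \cite{chen,bb} states that, for all smooth K\"ahler
potentials $\psi$ and $\varphi$,
\begin{equation}\label{eq_chen}
 \mathcal M(\psi)-\mathcal M(\varphi)\leq d(\psi,\varphi)\,\|S(\omega_\psi)-\bar S\|_{L^2}.
\end{equation}

Assume first that $\mu>0$. Fix $k$, and consider the path \eqref{eq_path} attached to the metrics
$\omega^k_\eps$ of Step 2, with $\mu''t$ added to $\varphi_t$. Let $f^k=-\mu H+\mu'm+\mu''$, the
potentials being those of $\omega^k_0$. By dominated convergence,
\[
 \frac{\mathcal M(\varphi_t)}t\longrightarrow-\int_{X_0}f^k\big(S(\omega^k_0)-\bar S\big)dV,
 \qquad\|\dot\varphi_t\|_{L^2}\longrightarrow\|f^k\|_{L^2}.
\]
Take $\omega_\psi=\omega$ and $\varphi=\varphi_t$ in \eqref{eq_chen}, and bound the distance by the
length of the path plus a constant. Letting $t\to\infty$ gives
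\[
 \int_{X_0}f^k\big(S(\omega^k_0)-\bar S\big)dV\leq\|f^k\|_{L^2}\,\|S(\omega)-\bar S\|_{L^2}.
\]
As $k\to\infty$, Lemma \ref{lem_graft}(ii) turns this into
$\|f\|_{L^2}^2\leq\|f\|_{L^2}\,\|S(\omega)-\bar S\|_{L^2}$.

If $\mu=0$, then $f=\ell_\alpha(m)-\bar S$, and the flow preserves each fibre. The corresponding path
has constant speed $\|f\|_{L^2}$, and $\mathcal M$ has constant slope $-\|f\|_{L^2}^2$ along it. So
\eqref{eq_chen} gives the same conclusion. \cqfd

\section{Examples}\label{s_ex}

Calabi's ansatz provides cusp degenerations; see \cite{acgt,sze06}. Let $D$ be locally a product of
curves, with metrics $\varpi_j$ of constant scalar curvatures $s_j$. Let $L\to D$ be a line bundle of
curvature $\sum p_j\varpi_j$, with $|p_j|<1$, and put $\Pi(u)=\prod(1+p_ju)$. Let $\Phi$ be smooth on
$[-1,1]$ and positive inside, with $\Phi(\pm1)=0$ and $\Phi'(\pm1)=\mp\Pi(\pm1)$. It defines a metric on
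$\PP(L\oplus\mathcal O)$ with moment map $u$ and scalar curvature
\[
 S=\sum_j\frac{s_j}{1+p_ju}-\frac{\Phi''}{\Pi}.
\]
If instead $\Phi$ has interior zeros of order exactly two, each interval between zeros defines a
Poincar\'e type metric.

\head{Ruled manifolds} On the ruled surface $\Sigma\to C$ of \cite{tf,sze09}, where $C$ has genus $2$,
the extremal profile $\Phi$ acquires a double zero in a critical class. The two halves satisfy (H2) for
the deformation to the normal cone of a section, and $G$ is the circle rotating the fibres. Condition (H1)
holds too. The same is true for $X=\Sigma\times C'$, where $C'$ is any curve of genus $g'\geq1$. Here
$h^{1,1}(X)=3+4g'$, and only a three-dimensional subspace consists of product classes. Our theorems
describe the wall, and both of its sides, in all directions.

\head{An example without Hamiltonian fields} For $0<q<p<1$, set
\[
 \Pi=(1-p^2u^2)(1-q^2u^2),\qquad\Phi=\tfrac89\,\Pi(1)\,(1-u^2)(u^2-\tfrac14)^2 .
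\]
The boundary conditions hold. We have $\Phi''=-\frac89\Pi(1)\,Q$, where $Q=30u^4-18u^2+\frac98$ is
positive on $[1,\infty)$. Take four factors with $p_j=\pm p,\pm q$. By partial fractions, $S$ is constant
when their scalar curvatures are
\[
 s_{\pm p}=-\frac{4\,\Pi(1)\,p^2\,Q(1/p)}{9\,(p^2-q^2)},\qquad
 s_{\pm q}=\frac{4\,\Pi(1)\,q^2\,Q(1/q)}{9\,(p^2-q^2)} .
\]
As $p$ runs from $q$ to $1$, $s_q$ decreases from $+\infty$ to $0$. So $s_q=q$ for a unique $p=p(q)$, which
is continuous in $q$ and tends to $1$ as $q\to0$. The ratio $s_p/p=-p\,Q(1/p)/(q\,Q(1/q))$ is then negative,
and tends to $0$ as $q\to0$. We can therefore choose $q$ such that it equals $(2-2g)/d$, for some integers
$g\geq2$ and $d\geq1$.

Let $M\to C$ be the projectivisation of a stable bundle of rank $2$ on a curve of genus $g$. It has no
holomorphic vector field, and it carries a local product metric whose factors have scalar curvatures $s_p$
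and $s_q$. Let $L_M$ be the tensor product of $K_{M/C}^{-1}$ with a line bundle of degree $d$ on $C$. Its
curvature has coefficients $p$ and $q$. Take
\[
 D=M\times M\times C_1,\qquad L=L_M\boxtimes L_M^{-1}\boxtimes\mathcal O,
\]
where $C_1$ is a flat elliptic curve. Exchanging the two copies of $M$, translating $C_1$ by a point of order
two, and inverting the fibres defines a free involution of $\PP(L\oplus\mathcal O)$. It sends $u$ to $-u$. Let
$X$ be the quotient; the two sections map onto one copy of $D$ in $X$.

Neither $L$ nor $L^{-1}$ has sections. So the Hamiltonian fields of $\PP(L\oplus\mathcal O)$ are the multiples
of the Euler field, which the involution reverses. Hence $X$ has no Hamiltonian field, and (H1) holds for the
deformation to the normal cone of $D$. The intervals $|u|<\frac12$ and $\frac12<u\leq1$ give the metrics
required in (H2). Near this class, $X$ therefore has a constant scalar curvature K\"ahler metric exactly where
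$W>0$.

\end{document}
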